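\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\h}{\mathfrak h}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}

\title[The Jensen--Varadhan large deviation principle]{The Jensen--Varadhan large deviation principle for asymmetric particle systems in the KPZ universality class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
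In last passage percolation, an upper tail deviation is produced by a network of exceptional paths, and the van den Berg--Kesten (BK) inequality shows that the costs of disjoint paths add. At positive temperature such inequalities are delicate, and sharp results on upper tails have mostly relied on integrability. For the exclusion process, Jensen and Varadhan conjectured a complete description: the deviations of speed $N$ are the weak solutions of the hydrodynamic equation, and their cost is the positive part of the entropy production. We prove this conjecture for the asymmetric simple exclusion process, for all irreducible finite range exclusion processes with a drift, and for misanthrope processes with bounded occupation and uniformly concave flux. A full large deviation principle was previously known for the totally asymmetric nearest neighbor process, through determinantal formulas and with a rate function defined by approximation. Our proof uses no exact formulas. It combines a BK inequality that holds at the exponential scale with a structure theorem for weak solutions.
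\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Background on upper tails at zero temperature}
Growth models in the Kardar--Parisi--Zhang (KPZ) class have two kinds of large deviations. On space and time scale $N$, moving the height by order $N$ has probability $e^{-\Theta(N^2)}$ in one direction and $e^{-\Theta(N)}$ in the other. The second direction is called the upper tail. It is cheaper because the noise only needs to be changed along curves.

In last passage percolation, these curves are paths of unusually large weight. The BK inequality \cite{BK} bounds the probability of several disjoint such paths by the product of their probabilities, which suggests a rate function that is a sum of integrals along curves. Large deviation principles of this form were proved for the directed landscape by Das, Dauvergne and Vir\'ag \cite{DDV}, and for lattice last passage percolation by Agarwal \cite{Aga}.

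\subsection{Upper tails in positive temperature}
At positive temperature, no single path certifies that the height is large. Ganguly, Hegde and Zhang \cite{GHZ} nevertheless proved a BK inequality for the KPZ line ensemble, up to a logarithmic shift and a small error. It is an input to the sharp upper tail estimates and tent-shaped limit profiles of \cite{GH}, and to the description of the conditioned polymer in \cite{GHZb}; see also \cite{LT} for space-time limit shapes. The proof in \cite{GHZ} goes through the integrable log-gamma polymer, and the same paper shows that its discrete inequality fails for other weights.

This leaves two basic questions. What is the cost of an \emph{arbitrary} space-time upper tail deviation at positive temperature? And does the answer depend on integrability?

For the asymmetric exclusion process, an answer to the first question was proposed by Jensen \cite{Jen} and Varadhan \cite{Var}. The density typically follows the entropy solution of a conservation law \cite{Rez}. The conjecture is that the deviations of speed $N$ are the other weak solutions, and that the cost of each is the positive part of its entropy production. For the totally asymmetric simple exclusion process (TASEP), they proved the upper bound, and the lower bound for special profiles. Vilensky \cite{Vil} enlarged the class of profiles. A general lower bound requires approximating an arbitrary weak solution by simple ones of nearly the same cost. The same obstacle appears for stochastic conservation laws \cite{BBMN,Mari}.

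Quastel and Tsai \cite{QT} proved a full large deviation principle for TASEP, which is a zero temperature model, from determinantal formulas. Their rate function is defined by approximation from a class of elementary solutions. To our knowledge, it had not been identified with the Jensen--Varadhan functional on all profiles. For the asymmetric simple exclusion process (ASEP), in which particles jump both ways, Das and Zhu \cite{DZ} computed the one-point upper tail rate for step initial data, again from exact formulas.

We prove the conjecture for a class of particle systems that includes ASEP and many models with no known integrable structure.

\subsection{Particle systems \& entropy production}

\subsubsection{The models}
Fix an integer $\kappa\ge1$. A configuration is an element $\xi\in\{0,\dots,\kappa\}^{\Z}$, and a particle jumps from $x$ to $y$ at rate $p(y-x)\,b(\xi_x,\xi_y)$. We assume the following.
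\begin{enumerate}
\item[(A1)] The kernel $p:\Z\setminus\{0\}\to[0,\infty)$ vanishes outside $[-R,R]$, and $\bar p:=\sum_z zp(z)>0$. For each $z\neq0$, one of $z,-z$ is a sum of elements of the support of $p$.
\item[(A2)] The rate $b(i,j)\ge0$ is nondecreasing in $i$ and nonincreasing in $j$. It is positive exactly when $i>0$ and $j<\kappa$.
\item[(A3)] We have $b(i,j)-b(j,i)=b(i,0)-b(j,0)$. There is a positive probability vector $\pi$ such that $\pi_i\pi_j\,b(i,j)=\pi_{i-1}\pi_{j+1}\,b(j+1,i-1)$ for $i>0$, $j<\kappa$.
\end{enumerate}
These are the misanthrope processes of Cocozza-Thivent \cite{Coc}. For $u\in[0,\kappa]$, let $\nu_u$ be the product measure whose marginal is the exponential tilt of $\pi$ with mean $u$ (a point mass at the endpoints). By (A3), each $\nu_u$ is invariant, on $\Z$ and on discrete circles. On a circle, (A3) also shows that the time reversal of the stationary process has kernel $p(-\,\cdot)$. It is thus the mirror image of the original process.

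The \emph{flux} $f(u):=\bar p\,\E_{\nu_u}[b(\xi_0,\xi_1)]$ is smooth and nonnegative on $[0,\kappa]$, and vanishes at both ends. Our last assumption is:
\begin{enumerate}
\item[(A4)] $f''<0$ on $[0,\kappa]$.
\end{enumerate}
Exclusion processes have $\kappa=1$, $b(i,j)=i(1-j)$ and $f(u)=\bar p\,u(1-u)$, so (A2)--(A4) hold automatically. ASEP is the case $R=1$. Another example is $b(i,j)=i(\kappa-j)$ for any $\kappa$.

The height function satisfies $\h(t,x)-\h(t,x-1)=\xi_x(t)$. The value $\h(t,x)$ decreases by one when a particle crosses the bond $(x,x+1)$ to the right, and increases by one when a particle crosses it to the left. Set
\[
h_N(t,x)=N^{-1}\h(Nt,Nx)
\]
for $(t,x)\in N^{-1}\Z^2$, $t\geq 0$, and interpolate bilinearly. We fix $T>0$ and view $h_N$ in $\mathcal C([0,T]\times\R)$, with the topology of locally uniform convergence.

\subsubsection{The Jensen--Varadhan functional}
A \emph{weak solution} is a Lipschitz function $h$ with $\partial_xh\in[0,\kappa]$ and $\partial_th+f(\partial_xh)=0$ almost everywhere. Define the entropy and the entropy flux by
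\[
\eta(u)=\sup_{\theta\in\R}\Big(\theta u-\log\sum_i\pi_ie^{\theta i}\Big),\qquad \psi(u)=\int_0^u\eta'(w)f'(w)\,dw .
\]
Both are continuous on $[0,\kappa]$, and $\eta''\ge4/\kappa^2$ in the interior. For exclusion, $\eta(u)=u\log u+(1-u)\log(1-u)$ up to an affine term, which plays no role. The \emph{entropy production} of a weak solution is the distribution
\[
\mu_h=\partial_t\,\eta(\partial_xh)+\partial_x\,\psi(\partial_xh)\qquad\text{on }(0,T)\times\R .
\]
Put
\begin{equation}\label{e.I}
I(h)=\sup\big\{\langle\mu_h,\varphi\rangle:\ \varphi\in \mathcal C_c^\infty((0,T)\times\R),\ 0\le\varphi\le1\big\},
\end{equation}
and $I(h)=\infty$ if $h$ is not a weak solution. By mollification, Lipschitz test functions give the same supremum. If $I(h)<\infty$, then $\mu_h$ is a Radon measure and $I(h)$ is the mass of its positive part $\mu_h^+$.

\subsubsection{Planes and tents}
A \emph{plane} of slope $u$ is a function $ux-f(u)t+\mathrm{const}$. A \emph{tent} is the minimum of two planes with slopes $u_->u_+$. The two planes agree on a line, the \emph{ridge}, which has velocity
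\[
v=\frac{f(u_-)-f(u_+)}{u_--u_+}.
\]
A tent with slopes in $[0,\kappa]$ is a weak solution. Its density drops from $u_-$ to $u_+$ across the ridge. Such a jump violates the entropy condition and is called an \emph{antishock}. The entropy production lives on the ridge, with mass per unit time
\begin{equation}\label{e.sigma}
\sigma(u_-,u_+)=\int_{u_+}^{u_-}\eta'(w)\big(v-f'(w)\big)\,dw>0 .
\end{equation}
We call $\sigma$ the \emph{cost} of the tent. It extends to a continuous antisymmetric function on $[0,\kappa]^2$.

\subsection{Main results}

\begin{theorem}\label{t.ldp}
Assume \textup{(A1)--(A4)}. Suppose the initial data are deterministic and $h_N(0,\cdot)\to h_0$ locally uniformly. Then $h_N$ satisfies the large deviation principle with speed $N$. The rate function is good, and equals $I(h)$ if $h(0,\cdot)=h_0$ and $\infty$ otherwise.
\end{theorem}

Every weak solution lies above the typical profile, by \eqref{e.super} below, so the theorem describes the upper tail. It also says that all other deviations have superexponentially small probability. For TASEP, it identifies the rate function of \cite{QT} with \eqref{e.I}.

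The second result is the deterministic statement behind Theorem~\ref{t.ldp}. For $z=(t,x)$, let $\partial^+h(z)$ be the set of $(a,u)$ such that
\[
h(t+s,x+y)\le h(z)+as+uy+o(|s|+|y|),
\]
and define $\partial^-h(z)$ by the reverse inequality. Set
\[
\Sigma_\delta=\big\{z\in(0,T)\times\R:\ a+f(u)>\delta\text{ for some }(a,u)\in\partial^+h(z)\big\},\qquad \Sigma=\bigcup_{\delta>0}\Sigma_\delta .
\]
These sets are projections of Borel sets, hence measurable for the one-dimensional Hausdorff measure $\HH$. Write $h_{z,r}=(h(z+r\,\cdot)-h(z))/r$ for the rescaling of $h$ around $z$.

\begin{theorem}\label{t.structure}
Let $I(h)<\infty$.
\begin{enumerate}[\upshape(i)]
\item Up to an $\HH$-null set, $\Sigma$ is covered by countably many Lipschitz graphs $x=\gamma(t)$. For $\HH$-a.e.\ $z\in\Sigma$, the functions $h_{z,r}$ converge to a tent as $r\to0$. If $\sigma(z)$ is its cost, then
\begin{equation}\label{e.formula}
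I(h)=\int_0^T\sum_{x:\,(t,x)\in\Sigma}\sigma(t,x)\,dt .
\end{equation}
\item There are weak solutions $h^n$ with the same initial data as $h$ such that $h^n\to h$ uniformly, $I(h^n)\to I(h)$, and each $\mu_{h^n}^+$ is supported on finitely many line segments.
\end{enumerate}
\end{theorem}

Formula \eqref{e.formula} is the additivity over disjoint curves that the BK inequality expresses at zero temperature. Part (ii) is the approximation needed for the lower bound.

\begin{remark}
Part (i) is close to known results. De Lellis, Otto and Westdickenberg \cite{DOW03} proved that solutions of finite entropy production have a rectifiable jump set with traces. Marconi \cite{Marc} proved, for the Burgers equation, that the entropy production is concentrated on that set. We give a different and short proof, because we need the conclusion under the hypothesis that $\HH(\Sigma_\delta)<\infty$ for all $\delta$. This hypothesis does not mention entropy, and it is what the particle system provides.
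\end{remark}

\subsection{Applications}
By the contraction principle, Theorem~\ref{t.ldp} gives the joint large deviations of the height at any finite set of space-time points. For step initial data at a fixed time, the answer is explicit.

\begin{corollary}\label{c.step}
Let $h_0(x)=\kappa\min(x,0)$, and let $\bar g$ be the typical profile at time $T$. Then $h_N(T,\cdot)$ satisfies the large deviation principle with speed $N$ and rate
\[
\int_\R\big(\eta(g')-\eta(\bar g')\big)\,dx
\]
for Lipschitz $g$ with $g'\in[0,\kappa]$ and $\bar g\le g\le h_0$. The rate is infinite for all other $g$.
\end{corollary}

Since $\eta$ is convex, the cheapest profile that lies above finitely many given points (below $h_0$) is the least concave majorant of $\bar g$ and these points. This is the tangent line picture found for the KPZ equation in \cite{GH}. As a check on the constants, for exclusion \eqref{e.sigma} gives
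\[
\sigma\Big(\frac{1+\sqrt y}2,\frac{1-\sqrt y}2\Big)=\bar p\,\big(\sqrt y-(1-y)\tanh^{-1}\sqrt y\big),
\]
which is the one-point rate obtained for ASEP in \cite{DZ}.

\subsection{Ideas of proofs}
The first step is a substitute for the BK inequality. Outside an event of superexponentially small probability, the height at the top of a wide space-time box is determined to leading order by the profile at its base and the noise inside it. Costs incurred in disjoint boxes therefore add.

We then need only two kinds of boxes. In the first, the initial profile is a plane. Any deviation then has a cost at least proportional to the \emph{side} of the box. A covering argument shows that a profile of finite cost is a weak solution with $\HH(\Sigma_\delta)<\infty$ for every $\delta$. No one-block or two-block estimate is needed. In the second kind of box, the initial profile is a tent. Stationarity and time reversal show that keeping it a tent costs exactly $\sigma$ per unit time. That time reversal explains the cost of an antishock is well known; see \cite{Var,BD}.

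The link between these boxes and a general profile is Lemma~\ref{l.defect}. It bounds the amount by which $h$ exceeds the Hopf--Lax evolution of its own past by the length of $\Sigma_\delta$ in the backward cone, up to an error of order $\delta$. Iterating this bound shows that only the part of $\Sigma_\delta$ on a single Lipschitz curve matters. This gives rectifiability, and a Liouville argument then gives the tents. The same bound shows that discarding a short portion of $\Sigma_\delta$ changes $h$ only slightly in the uniform norm. So $h$ can be produced by planting finitely many tents, in the spirit of the planted networks of \cite{DDV}.

\subsection{Organization of paper}
Section~\ref{s.bk} proves the BK inequality for disjoint boxes. Section~\ref{s.pde} is deterministic and proves Theorem~\ref{t.structure}. Section~\ref{s.ldp} proves Theorem~\ref{t.ldp}. Section~\ref{s.gen} treats the circle and random initial data, and Appendix~\ref{s.app} proves Corollary~\ref{c.step}.

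\subsection*{Notation}
The constants $C,c>0$ depend only on the model and on $T$, unless stated otherwise. A sequence of events is \emph{negligible} if $N^{-1}\log\P\to-\infty$. We suppress integer parts. A \emph{profile} is a Lipschitz function with spatial slopes in $[0,\kappa]$. We fix
\[
\lambda=\max b\cdot\sum_zp(z),\qquad V=\max_{[0,\kappa]}|f'|,\qquad K=\max(2V,\,4e^2R\lambda).
\]

\section{BK for disjoint boxes}\label{s.bk}

\subsection{Box processes}
Attach to each ordered pair $(x,y)$ a Poisson clock of rate $p(y-x)\max b$. Each ring carries an independent mark, uniform on $[0,\max b]$. A particle jumps from $x$ to $y$ if the mark is less than $b(\xi_x,\xi_y)$. All processes are run with the same clocks.

For $z=(t,x)$ and $r>0$, define the box
\[
B(z,r)=[t-r,t]\times[x-Kr,x+Kr].
\]
Its \emph{base} is its side at time $t-r$. A \emph{box process} lives on the sites of the box (scaled by $N$), starts at the base, and uses only the rings with both ends in the box. Its heights at the two ends are thus frozen. For a profile $g$, let $X_N(z,r;g)$ be the rescaled height at $z$ of the box process started from the heights $\lfloor Ng(t-r,\cdot/N)\rfloor$. These variables are independent for boxes with disjoint interiors.

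\begin{proposition}\label{p.local}
Fix $z,r,g$ and $\eps>0$. Outside a negligible event,
\[
\inf_{\mathrm{base}}(h_N-g)-\eps\ \le\ h_N(z)-X_N(z,r;g)\ \le\ \sup_{\mathrm{base}}(h_N-g)+\eps .
\]
The bound on the exceptional probability is uniform in the initial data of $h_N$. The same holds for the process on a circle of macroscopic length greater than $2Kr$.
\end{proposition}

By independence, we obtain the inequality that we use in place of BK.

\begin{corollary}\label{c.bk}
Let $B(z_i,r_i)$ be finitely many boxes with disjoint interiors, $g_i$ profiles and $y_i\in\R$. Let $\mathsf A_i$ be the event that $h_N\le g_i$ on the base of the $i$th box and $h_N(z_i)\ge y_i$. For every $\eps>0$ and $M<\infty$, and all large $N$,
\[
\P\Big(\bigcap_i\mathsf A_i\Big)\le\prod_i\P\big(X_N(z_i,r_i;g_i)\ge y_i-\eps\big)+e^{-MN}.
\]
In any of the boxes, one may reverse both inequalities in $\mathsf A_i$ and use $\{X_N\le y_i+\eps\}$ on the right.
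\end{corollary}

\subsection{Proof of the comparison}
Given two configurations, we say that site $x$ carries $|\xi_x-\xi'_x|$ \emph{discrepancies}, with the sign of $\xi_x-\xi'_x$. If a ring from $x$ to $y$ moves a particle of $\xi$ but not of $\xi'$, then $\xi_x>\xi'_x$ or $\xi_y<\xi'_y$, by (A2). The same holds with the roles exchanged. So a ring used by both processes creates no discrepancy. It moves at most one from one of its ends to the other, where it annihilates one of the opposite sign if there is any.

Proposition~\ref{p.local} follows by combining the next two lemmas.

\begin{lemma}\label{l.speed}
Start a box process from the restriction of $h_N$ to the base. Outside a negligible event, its rescaled height at $z$ is within $\eps$ of $h_N(z)$.
\end{lemma}

\begin{proof}
Discrepancies in the box are created only within distance $R$ of its ends. Label them. The difference of the two heights at the central bond is the signed net number of discrepancies that have crossed it, and each label contributes at most one in absolute value. If the difference exceeds $m=\eps N$, then $m$ labels have traveled from the ends to the center.

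Each of them has followed a chain of at least $k=KrN/(2R)$ rings at increasing times, and different labels use different rings. The expected number of chains of $k$ rings that start within distance $R$ of an end is at most
\[
2R\,\frac{(2\lambda rN)^k}{k!}\le 2R\Big(\frac{4eR\lambda}K\Big)^k\le2Re^{-k}.
\]
The factorial moment measures of a Poisson process are product measures. Hence the expected number of $m$-tuples of disjoint chains is at most $(2Re^{-k})^m$, which decays exponentially in $N^2$.
\end{proof}

For $R=1$, the coupling preserves the order of height functions and the next lemma holds with $\eps=0$. For longer jumps the order is not preserved. The lemma is then a superexponential form of the macroscopic stability of Bramson and Mountford \cite{BM}.

\begin{lemma}\label{l.stable}
Let $\h,\h'$ be two box processes in $B(z,r)$. Put $d=\h-\h'$, and let $m_0$ be the initial maximum of $d$. Outside a negligible event, uniformly in the initial data, $d\le m_0+\eps N$ throughout the box.
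\end{lemma}

\begin{proof}
Since $d(x)-d(x-1)=\xi_x-\xi'_x$, we can assign to the discrepancies at $x$ the \emph{levels} $j\in\Z$ with
\[
\min(d(x-1),d(x))<j\le\max(d(x-1),d(x)).
\]
Let $W$ be the sum of $(j-m_0)_+$ over all discrepancies. Initially $W=0$. As $d$ is frozen at the ends, $d\ge m_0+m$ at any site forces $W\ge m^2/2$.

Call a ring \emph{mixed} if the closed interval between its ends carries discrepancies of both signs. If a ring is not mixed, then $d$ is monotone across that interval before and after the ring, with the same end values. So $W$ does not change. A mixed ring affects only the levels in its interval. There are at most $C$ of them, their number does not increase, and all levels before and after the ring are within $C$ of one another. So $W$ increases by at most $C$. It is therefore enough to show that the number $Y$ of mixed rings is less than $N^{3/2}$ outside a negligible event.

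By (A1), there is $R'$ such that any two sites of $[x,x+R]$ are joined, in one of the two directions, by a self-avoiding path with steps in the support of $p$ that stays within $R'$ of $x$. Let $A_s$ count the sites $x$ farther than $R'$ from the ends for which $[x,x+R]$ carries both signs at microscopic time $s$. Mixed rings occur at rate at most $C(A_s+1)$.

Take such an $x$, and such a path between two opposite discrepancies. With probability at least $c$, the only rings that touch the path during $(s,s+1]$ are a fixed large number of sweeps along it, with marks below every positive value of $b$. These sweeps pack the particles of both configurations toward the end of the path. The two configurations are then ordered on the path, so an annihilation has occurred. For sites $x$ more than $2R'+R$ apart, these events are independent. If $Z_s$ is the number of annihilations during $(s,s+1]$ and $\mathcal F_s$ is the past, we get
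\[
\E\big[e^{-Z_s}\mid\mathcal F_s\big]\le e^{-cA_s}.
\]
There are at most $C'N$ annihilations in total, with $C'$ depending on $r$. Measure time from the base. Iterating the last bound gives $\E\exp(c\sum_{0\le i<rN}A_{s+i})\le e^{C'N}$ for each $s\in[0,1)$. By Jensen's inequality in $s$,
\[
\E\exp\Big(c\int_0^{rN}A_s\,ds\Big)\le e^{C'N}.
\]
So the compensator $\bar Y$ of $Y$ is at most $N^{3/2}/4$ outside a negligible event. Finally, $\E\,e^{Y-(e-1)\bar Y}\le1$, which gives $\P(Y\ge N^{3/2},\ \bar Y\le N^{3/2}/4)\le e^{-N^{3/2}/2}$.
\end{proof}

\subsection{Reduction to local rates}
Let $\mathcal L$ be the compact set of profiles on $[0,T]\times\R$ that start from $h_0$ and are $C_0$-Lipschitz in time. Here $C_0\ge\max f$ is a large constant.

\begin{lemma}\label{l.compact}
For every open set $\mathcal U\supset\mathcal L$, the event $\{h_N\notin\mathcal U\}$ is negligible.
\end{lemma}

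\begin{proof}
Fix a square of side $r$. Outside a negligible event, at most $C(rN)^2$ rings cross its bonds. Some bond is then crossed by at most $CrN$ rings. Since slopes are bounded, the oscillation of $h_N$ on the square is at most $C_0r$. Apply this to the squares of a grid in a bounded window. By the Arzel\`a--Ascoli theorem, functions with these bounds lie in $\mathcal U$ once the grid is fine and the window and $N$ are large.
\end{proof}

With the supremum taken over neighborhoods of $h$, define
\[
I^-(h)=\sup_{\mathcal U\ni h}\liminf_{N\to\infty}-\tfrac1N\log\P(h_N\in\mathcal U),
\]
and define $I^+(h)$ in the same way with $\limsup$. Both are lower semicontinuous, and both are infinite outside $\mathcal L$. The large deviation lower bound holds with rate $I^+$, by definition. The upper bound holds with rate $I^-$, by Lemma~\ref{l.compact} and a finite covering. Theorem~\ref{t.ldp} thus reduces to
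\begin{equation}\label{e.goal}
I^+\le I\le I^-\qquad\text{on }\mathcal L .
\end{equation}

\section{Inputs and tools for weak solutions}\label{s.pde}

We use two standard facts about Hausdorff measure \cite[Theorems 2.1 and 6.2]{Mat}.
\begin{enumerate}
\item[(H1)] Suppose each point of a set $E\subset\R^2$ is the center of arbitrarily small balls from a given family. Then the supremum of the sum of the radii, over finite disjoint subfamilies, is at least $\HH(E)/10$. This follows from the $5r$-covering lemma.
\item[(H2)] If $E$ is measurable and $\HH(E)<\infty$, then for $\HH$-a.e.\ $z\notin E$, the part of $E$ within distance $r$ of $z$ has measure $o(r)$.
\end{enumerate}
Call a weak solution \emph{tame} if $\HH(\Sigma_\delta)<\infty$ for every $\delta>0$.

\subsection{The Hopf--Lax defect}
Extend $f$ to a $\mathcal C^2$ function on $\R$ with $-C\le f''\le-c$. Let $L(v)=\sup_u(f(u)-uv)$. This function is convex with bounded second derivative, and
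\[
L(v)=f(u)-uv,\qquad L'(v)=-u\qquad\text{when }v=f'(u).
\]
The Hopf--Lax semigroup is
\[
S_rg(x)=\sup_{v\in\R}\big[g(x-vr)-rL(v)\big].
\]
If $g$ is a profile, then $-L'(v)\in[0,\kappa]$ at any maximizer, so $|v|\le V$. The function $S_tg$ is a weak solution and is semiconvex in $x$ for $t>0$. Its slope is the entropy solution of $\partial_tu+\partial_xf(u)=0$, which is continuous in time with values in $L^1_{\rm loc}$ \cite{Daf}.

Every weak solution has $\partial_th+v\,\partial_xh\ge-L(v)$ almost everywhere. Therefore
\begin{equation}\label{e.super}
h(t,x)\ge h(t-r,x-vr)-rL(v)\qquad\text{for all }v\in\R .
\end{equation}
Planes of any real slope $u$ also satisfy \eqref{e.super}, with equality when $v=f'(u)$. For $z=(t,x)$, define the \emph{defect} and the backward cone by
\begin{align*}
D(z,r)&=h(z)-S_r[h(t-r,\cdot)](x)\ \ge\ 0,\\
\Delta(z,r)&=\{(s,y):\ t-r<s<t,\ |y-x|\le V(t-s)\}.
\end{align*}

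\begin{lemma}\label{l.defect}
For every weak solution and every $\delta>0$,
\begin{equation}\label{e.defect}
D(z,r)\le\delta r+C\,\HH\big(\Sigma_\delta\cap\Delta(z,r)\big).
\end{equation}
Conversely, $\liminf_{r\to0}D(z,r)/r\ge\delta$ at every $z\in\Sigma_\delta$.
\end{lemma}

\begin{proof}
For $s\in[t-r,t]$, let
\[
M(s)=\max_{|v|\le V}\big[h(s,x-v(t-s))-(t-s)L(v)\big].
\]
This function is $C$-Lipschitz, and $D(z,r)=M(t)-M(t-r)$. Let $s\in(t-r,t)$ be a point of differentiability. Let $v=f'(u)$ be a maximizer, and put $y=x-v(t-s)$. For all $(s',y')$ near $(s,y)$,
\[
h(s',y')\le M(s')+(t-s')\,L\Big(\frac{x-y'}{t-s'}\Big),
\]
with equality at $(s,y)$. The last term has gradient $(-f(u),u)$ there. Hence $(M'(s)-f(u),u)\in\partial^+h(s,y)$. So $M'(s)>\delta$ only if $s$ lies in the projection of $\Sigma_\delta\cap\Delta(z,r)$ onto the time axis. Integrating gives \eqref{e.defect}.

If $(a,u)\in\partial^+h(z)$, then comparison with a plane of slope $u$ gives $S_r[h(t-r,\cdot)](x)\le h(z)-(a+f(u))r+o(r)$. This is the second claim.
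\end{proof}

\subsection{Antishocks}
In this subsection, a \emph{graph} is a set $\{(t,\gamma(t))\}$ with $\gamma$ a $V$-Lipschitz function.

\begin{proposition}\label{p.tents}
Let $h$ be tame. Up to an $\HH$-null set, $\Sigma$ is covered by countably many graphs. For $\HH$-a.e.\ $z\in\Sigma$, the functions $h_{z,r}$ converge locally uniformly to a tent as $r\to0$.
\end{proposition}

\begin{proof}
\emph{Step 1: covering by graphs.} Choose a countable union $\Gamma$ of graphs that maximizes $\HH(\Gamma\cap\Sigma_{1/n})$ for every $n$. This is possible because these measures are finite. Every graph then meets $\Sigma\setminus\Gamma$ in a null set. We claim that
\begin{equation}\label{e.defect2}
D(z,r)\le\delta r+C\,\HH\big(\Sigma_\delta\cap\Gamma\cap\overline{\Delta(z,r)}\big).
\end{equation}
Set $z_0=z$. Given $z_i$, let $z_{i+1}$ be a maximizing point in the definition of $D(z_i,r/n)$. Convexity of $L$ gives $D(z,r)\le\sum_{i<n}D(z_i,r/n)$. The cones $\Delta(z_i,r/n)$ are disjoint, so by \eqref{e.defect},
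\[
D(z,r)\le\delta r+C\,\HH\Big(\Sigma_\delta\cap\bigcup_{i<n}\Delta(z_i,r/n)\Big).
\]
Along a subsequence, the polygons through the $z_i$ converge uniformly to a graph $\gamma\subset\overline{\Delta(z,r)}$. The union of the cones eventually lies in any given neighborhood of $\gamma$. Since $\HH(\Sigma_\delta)<\infty$, we get $D(z,r)\le\delta r+C\HH(\Sigma_\delta\cap\gamma)$. This proves \eqref{e.defect2}.

By \eqref{e.defect2} and (H2), $D(z,r)=o(r)$ for $\HH$-a.e.\ $z\notin\Gamma$. By Lemma~\ref{l.defect}, such a point is not in $\Sigma$. Thus $\HH(\Sigma\setminus\Gamma)=0$.

\emph{Step 2: properties of the limits.} Fix a graph $\gamma$. For $\HH$-a.e.\ $z=(t,\gamma(t))\in\Sigma$, both $\gamma$ and $h(\cdot,\gamma(\cdot))$ are differentiable at $t$. By (H2), we may also assume that for every $\delta$, the part of $\Sigma_\delta\setminus\gamma$ within distance $r$ of $z$ has measure $o(r)$.

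Fix such a $z$. Put $v=\gamma'(t)$, and choose $(a,u)\in\partial^+h(z)$ with $a+f(u)>0$. Let $\ell$ be the line $y=vs$. Every subsequential limit $g$ of $h_{z,r}$ is a profile on $\R^2$ that satisfies \eqref{e.super} and the following.
\begin{enumerate}[(a)]
\item $g(s,y)\le as+uy$. Equality holds on $\ell$, because $g$ is linear on $\ell$.
\item The defect of $g$ is zero for every cone whose closure misses $\ell$. This follows from \eqref{e.defect}, since the corresponding cones for $h$ miss $\gamma$ when $r$ is small.
\end{enumerate}

\emph{Step 3: identification.} The uniformly concave function $w\mapsto f(w)-wv+a+uv$ is positive at $u$. So it has two real roots $u_+<u<u_-$, and $f'(u_-)<v<f'(u_+)$. Write $\Pi_w(s,y)=wy-f(w)s$. Both $\Pi_{u_\pm}$ agree with $g$ on $\ell$. We show that $g=\min(\Pi_{u_-},\Pi_{u_+})$.

From a point to the right of $\ell$, the backward line of velocity $f'(u_+)$ hits $\ell$. So \eqref{e.super} gives $g\ge\Pi_{u_+}$ at that point. Likewise $g\ge\Pi_{u_-}$ to the left of $\ell$.

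For the reverse inequality, take $z_0\notin\ell$. Given $z_n\notin\ell$, let $r_n$ be its horizontal distance to $\ell$ divided by $4V$. By (b), there is a point $z_{n+1}\notin\ell$, earlier by time $r_n$ and in the closed backward cone of $z_n$, for which \eqref{e.super} is an equality for $g$. Planes satisfy \eqref{e.super}, so for every $w$ and $n$,
\[
(g-\Pi_w)(z_0)\le(g-\Pi_w)(z_n).
\]
Let $s_n$ be the time of $z_n$. For $w=u$, the right side is at most $(a+f(u))s_n$, by (a). So $s_n$ is bounded below. Hence $\sum r_n<\infty$, and $z_n$ converges to a point of $\ell$. Taking $w=u_\pm$ now gives $g(z_0)\le\Pi_{u_\pm}(z_0)$.

Thus $g$ is a tent that does not depend on the subsequence. Its slopes lie in $[0,\kappa]$ because $g$ is a profile.
\end{proof}

For tame $h$, define the measure $\tau(E)=\int\#\{x:(t,x)\in E\cap\Sigma\}\,dt$. By Proposition~\ref{p.tents}, it is comparable to the restriction of $\HH$ to $\Sigma$. Let
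\[
J(h)=\int_\Sigma\sigma\,d\tau\in[0,\infty]
\]
be the right side of \eqref{e.formula}. The next lemma replaces $\Sigma$ by finitely many tents. We will use it three times.

\begin{lemma}\label{l.grid}
Let $h$ be tame and $\delta>0$. There are an integer $n$ and a number $J_\delta\le J(h)$, with $J_\delta\to J(h)$ as $\delta\to0$, such that the following holds. For $r=T/m$, put $t_k=kr$. For each $1\le k\le m$ there are at most $n$ tents $\Lambda_{k,j}$, with costs $\sigma_{k,j}$ and with ridges through points $z_{k,j}=(t_k,x_{k,j})$, such that as $r\to0$:
\begin{enumerate}[\upshape(a)]
\item $r\sum_{k,j}\sigma_{k,j}\to J_\delta$;
\item $|x_{k,j}-x_{k,j'}|$ is bounded away from zero for $j\ne j'$;
\item $|h-\Lambda_{k,j}|=o(r)$ on $[t_{k-1},t_k]\times[x_{k,j}-3Kr,x_{k,j}+3Kr]$, uniformly in $k,j$;
\item $D((t_k,x),r)\le e_k$ whenever $|x-x_{k,j}|>2Kr$ for all $j$, where $\sum_ke_k\le C\delta$.
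\end{enumerate}
\end{lemma}

We call $(t_k,x)$ \emph{far} if it is as in (d), and \emph{near} $z_{k,j}$ if $|x-x_{k,j}|\le2Kr$.

\begin{proof}
By Proposition~\ref{p.tents} and the theorems of Lusin and Egorov, there is a set $F\subset\Sigma_\delta$ with $\HH(\Sigma_\delta\setminus F)\le\delta$ and the following properties. It is a disjoint union of compact sets $F_1,\dots,F_n$, each contained in a graph. On $F$, the convergence to tents is uniform and $\sigma$ is continuous. Put $J_\delta=\int_F\sigma\,d\tau$. Since $\sigma$ is bounded, $J_\delta\to J(h)$.

Whenever $F_j$ meets $[t_{k-1},t_k]\times\R$, choose a point in the intersection. Let $\Lambda_{k,j}$ be the limiting tent at that point, translated so that its ridge passes through the point at the height of $h$. Then (b) and (c) are immediate. Consider the step function equal to $\sigma_{k,j}$ on the intervals $(t_{k-1},t_k)$ selected for $F_j$, and to zero elsewhere. It converges a.e.\ to $\sigma$ on the time projection of $F_j$, which is compact, and to zero off it. This gives (a).

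The part of $F_j$ in the $k$th slab lies within horizontal distance $2Vr$ of $x_{k,j}$. As $K\ge2V$, the cone of a far point misses $F$. So (d) follows from \eqref{e.defect} with
\[
e_k=\delta r+C\,\HH\big((\Sigma_\delta\setminus F)\cap((t_{k-1},t_k)\times\R)\big).\qedhere
\]
\end{proof}

\subsection{Entropy production}
We first note a continuity property. Suppose weak solutions $h^n$ converge locally uniformly to a weak solution $h$, and let $U_n,U$ be their spatial slopes. Then $U_n\to U$ weakly, and $f(U_n)\to f(U)$ weakly by the equation. Since
\[
c|U_n-U|^2\le f(U)+f'(U)(U_n-U)-f(U_n),
\]
we get $U_n\to U$ in $L^2_{\rm loc}$. Therefore
\begin{equation}\label{e.lsc}
\mu_{h^n}\to\mu_h\ \text{ as distributions},\qquad I(h)\le\liminf_n I(h^n).
\end{equation}

The next proof uses a test function of De Lellis, Otto and Westdickenberg \cite{DOW04}, in a quantitative form like that of Lamy and Otto \cite{LO}.

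\begin{lemma}\label{l.tame}
If $I(h)<\infty$, then $h$ is tame.
\end{lemma}

\begin{proof}
Let $\delta\le1$ and $z\in\Sigma_\delta$, and choose $(a,u)\in\partial^+h(z)$ with $a+f(u)>\delta$. Let $\theta$ be a small constant multiple of $\delta^2$. For all small $r$, the function $g=h_{z,r}$ satisfies $g\le as+uy+\theta/4$ on the unit disc. On this disc, put
\[
\varphi=\Big(g-as-uy-\theta\big(s^2+y^2-\tfrac12\big)\Big)_+ .
\]
Then $0\le\varphi\le1$, $\varphi$ vanishes near the boundary, and $\varphi(0)=\theta/2$. So $\Omega=\{\varphi>0\}$ has area at least $c\theta^2$.

Let $U=\partial_yg$, viewed as a random variable under the uniform measure on $\Omega$. From $\int\nabla\varphi=0$ we get $\E U=u+O(\theta)$ and $\E f(U)=-a+O(\theta)$. Hence $f(\E U)-\E f(U)\ge\delta/2$, and so $\operatorname{Var}U\ge c\delta$. Moreover, on $\Omega$,
\[
\nabla\varphi=\big(\E f(U)-f(U),\ U-\E U\big)+O(\theta).
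\]
It follows that
\[
\langle\mu_g,\varphi\rangle=|\Omega|\Big(\Cov(\eta(U),f(U))-\Cov(\psi(U),U)+O(\theta)\Big).
\]
For $w<w'$, write $[\,\cdot\,]$ for the increment from $w$ to $w'$. Then
\[
[\eta][f]-[\psi](w'-w)=-\frac12\int_w^{w'}\!\!\int_w^{w'}\big(\eta'(\alpha)-\eta'(\beta)\big)\big(f'(\alpha)-f'(\beta)\big)\,d\alpha\,d\beta\ge c(w'-w)^4 .
\]
Applying this to two independent copies of $U$ shows that the difference of covariances is at least $c\delta^2$. By the choice of $\theta$, we get $\langle\mu_g,\varphi\rangle\ge c\delta^6$.

After undoing the scaling, we have a test function in the ball of radius $r$ about $z$ whose pairing with $\mu_h$ is at least $c\delta^6r$. Summing over disjoint balls and using (H1) gives $I(h)\ge c\delta^6\HH(\Sigma_\delta)$.
\end{proof}

\begin{proposition}\label{p.IJ}
If $h$ is tame, then $I(h)=J(h)$.
\end{proposition}

\begin{proof}
\emph{Step 1: $J\le I$.} Assume $I(h)<\infty$, and let $F=\bigcup F_j$ be as in the proof of Lemma~\ref{l.grid}. Write $B^\circ$ for the interior of a box. Applying \eqref{e.lsc} to $h_{z,r}$ gives
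\[
\liminf_{r\to0}\,r^{-1}\mu_h^+(B^\circ(z,r))\ge\sigma(z)\qquad(z\in F).
\]
For small $r$, the set of $z\in F$ whose box contains a given point lies in a single $F_j$ and in a time interval of length $r$. So it has $\tau$-measure at most $r$. Fatou's lemma and Fubini's theorem give $J_\delta\le I(h)$. Now let $\delta\to0$.

\emph{Step 2: an approximation.} We use the tents of Lemma~\ref{l.grid} to construct a weak solution $h^r$ with $h^r(0,\cdot)=h(0,\cdot)$, one slab at a time. Let $g=h^r(t_{k-1},\cdot)$ and $s=t-t_{k-1}\in(0,r]$. Suppose $\Lambda_{k,j}$ has slopes $u_\pm$ and its ridge passes through $(t_{k-1},y)$. Its \emph{fan} is the region $f'(u_-)\le(x-y)/s\le f'(u_+)$. Put
\[
W_j(t,x)=g(y)+\begin{cases}\Lambda_{k,j}(t,x)-\Lambda_{k,j}(t_{k-1},y)&\text{in the fan},\\ -sL((x-y)/s)&\text{outside it},\end{cases}
\]
and
\[
h^r(t,\cdot)=\max\Big(S_sg,\ \max_jW_j(t,\cdot)\Big).
\]
The two expressions for $W_j$ agree to first order on the boundary of the fan. Outside the fan, $W_j\le S_sg$. For small $r$ the fans are disjoint. Thus $h^r$ is Lipschitz, and its gradient agrees a.e.\ with that of $S_sg$ or of a tent. So $h^r$ is a weak solution.

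The map $g\mapsto h^r(t_k,\cdot)$ is monotone and commutes with adding constants, so it does not increase uniform distances. Its value at $x$ depends only on $g$ within distance $Vr$ of $x$. Apply it to $h(t_{k-1},\cdot)$. At far points, the result is within $e_k$ of $h(t_k,\cdot)$, by (d). At points near $z_{k,j}$, it is within $o(r)$ of $h(t_k,\cdot)$, by (c). Indeed, at these points the map sends $\Lambda_{k,j}(t_{k-1},\cdot)$ to $\Lambda_{k,j}(t_k,\cdot)$, because the Hopf--Lax evolution of a tent equals the tent outside the fan and lies below it inside. Summing over $k$ gives
\begin{equation}\label{e.approx}
\limsup_{r\to0}\|h^r-h\|_\infty\le C\delta .
\end{equation}

\emph{Step 3: its entropy production.} Inside a slab, $h^r$ is locally semiconvex in $x$ away from the ridges. Near a ridge, it becomes so after adding $\kappa$ times the distance to the ridge. So $U=\partial_xh^r$ has locally bounded variation in $x$, and by the equation also in $t$.

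By Vol'pert's chain rule \cite[Theorem 3.96]{AFP}, the entropy production in the open slab is concentrated on the jump set of $U$. Its density per unit time is $\sigma(U_{\rm left},U_{\rm right})$. (One applies the chain rule to smooth convex entropies whose derivatives converge to $\eta'$ in $L^1$. The bound \eqref{e.cost} below passes to the limit.)

Wherever $h^r$ is locally semiconvex, jumps have $U_{\rm left}<U_{\rm right}$, so this density is negative. The remaining points are those on the ridge of some $\Lambda_{k,j}$ at which $h^r=W_j$. At almost every such point, $h^r$ and $\Lambda_{k,j}$ have the same derivative along the ridge. If $v$ is the velocity of the ridge, both traces $w$ of $U$ then solve $wv-f(w)=u_\pm v-f(u_\pm)$. So they lie in $\{u_-,u_+\}$, and the density is at most $\sigma_{k,j}$.

No entropy is produced on the lines $t=t_k$, since $U(t,\cdot)$ is continuous in $L^1_{\rm loc}$ there. From below, this follows from the bound on the variation. From above, it follows from the continuity of the entropy solution, as the fans shrink to points. We conclude that $\mu_{h^r}^+$ is supported on the ridge segments, and that
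\begin{equation}\label{e.cost}
I(h^r)\le r\sum_{k,j}\sigma_{k,j}.
\end{equation}
Let $r\to0$ and then $\delta\to0$ along a diagonal sequence. By \eqref{e.approx}, \eqref{e.cost} and \eqref{e.lsc}, $I(h)\le J(h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.structure}]
Part (i) follows from Lemma~\ref{l.tame} and Propositions~\ref{p.tents} and~\ref{p.IJ}. For (ii), take the diagonal sequence just constructed. It satisfies $\limsup I(h^n)\le J(h)=I(h)$, and \eqref{e.lsc} gives the reverse bound.
\end{proof}

\section{From boxes to the large deviation principle}\label{s.ldp}

\subsection{Planes}

\begin{lemma}\label{l.plane}
Let $\Pi$ be a plane of slope $u\in[0,\kappa]$, and let $\delta\in(0,1]$. For all large $N$,
\[
\P\big(|X_N(z,r;\Pi)-\Pi(z)|\ge\delta r\big)\le e^{-c\delta^2rN}.
\]
\end{lemma}

\begin{proof}
Put $n=rN$, and consider the process on $\Z$ started from $\nu_u$ with $\h(0,0)=0$. Let $j_x$ be the instantaneous current across $(x,x+1)$. It is a bounded local function with mean $f(u)$. We have
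\[
\frac1n\sum_{x=1}^n\big(\h(0,x)-\h(n,x)\big)=nf(u)+Y+\frac Mn,\qquad Y=\frac1n\int_0^n\sum_{x=1}^n\big(j_x(s)-f(u)\big)\,ds .
\]
Here $M$ is the value at time $n$ of a martingale with bounded jumps and jump rate at most $Cn$. So $|M|\le\delta n^2/10$ outside a negligible event. By Jensen's inequality in time, stationarity and finite range dependence, $\E e^{\theta Y}\le e^{C\theta^2n}$ for all $\theta$. So $|Y|\le\delta n/10$ except with probability $2e^{-c\delta^2n}$. Hoeffding's maximal inequality gives, with the same exceptional probability,
\[
\max_{1\le x\le n}|\h(s,x)-\h(s,0)-ux|\le\delta n/10
\]
at each of the times $s=0,n$. Therefore $\P(|\h(n,0)+nf(u)|\ge\delta n/2)\le Ce^{-c\delta^2n}$.

The initial configuration is independent of the clocks. With probability tending to one, it is within $\delta n/4$ of the plane on the base of the box. The claim now follows from Proposition~\ref{p.local}.
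\end{proof}

\begin{proposition}\label{p.finite}
If $I^-(h)<\infty$, then $h$ is a tame weak solution. If $I^-(h)=0$, then $h(t,\cdot)=S_th_0$.
\end{proposition}

\begin{proof}
We know that $h\in\mathcal L$. For $\delta\le1$, let $E_\delta$ be the union of $\Sigma_\delta$ and the set of points at which some $(a,u)\in\partial^-h$ has $a+f(u)<-\delta$.

Let $z\in\Sigma_\delta$. For all small $r$, there is a plane $\Pi$ with $h<\Pi$ on the base of $B(z,r)$ and $h(z)>\Pi(z)+\delta r/2$. At the other points of $E_\delta$, the same holds with the inequalities and the sign of $\delta$ reversed. For finitely many boxes, these conditions define a neighborhood of $h$. If the boxes are disjoint, then Corollary~\ref{c.bk} and Lemma~\ref{l.plane} give
\[
I^-(h)\ge c\delta^2\sum_ir_i .
\]
By (H1), $\HH(E_\delta)<\infty$ for every $\delta$. In particular, each $E_\delta$ has zero area. By Rademacher's theorem $h$ is a weak solution, and it is tame. If $I^-(h)=0$, then $\Sigma$ is empty, and all defects vanish by \eqref{e.defect}.
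\end{proof}

\begin{corollary}\label{c.hydro}
Let $g$ be a profile, $z=(t,x)$ and $r,\alpha>0$. There is $c'>0$, depending on these, such that for large $N$,
\[
\P\big(|X_N(z,r;g)-S_r[g(t-r,\cdot)](x)|>\alpha\big)\le e^{-c'N}.
\]
\end{corollary}

\begin{proof}
Consider the process on $\Z$ with $h_0=g(t-r,\cdot)$ and $T=r$. On the closed set $\{h:|h(r,x)-S_rh_0(x)|\ge\alpha/2\}$, the function $I^-$ is positive. Its level sets are compact, so its infimum there is positive. Apply the upper bound with rate $I^-$, and then Proposition~\ref{p.local}.
\end{proof}

\subsection{Tents}
The next lemma gives the exact cost of an antishock. Its upper bound constrains only a point of the ridge, while its lower bound controls the whole tent. We use this difference in the proof of Theorem~\ref{t.ldp}.

\begin{lemma}\label{l.tent}
Let $\Lambda$ be a tent with slopes in $[0,\kappa]$ and cost $\sigma$, and let $z$ lie on its ridge.
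\begin{enumerate}[\upshape(i)]
\item For every $\theta>0$ there is $\eps>0$, independent of $\Lambda$ and $r$, such that
\[
\limsup_{N\to\infty}\tfrac1N\log\P\big(X_N(z,r;\Lambda)\ge\Lambda(z)-\eps r\big)\le-r(\sigma-\theta).
\]
\item For every $\eps>0$ and finitely many points $z_i$ with the same time coordinate as $z$,
\[
\liminf_{N\to\infty}\tfrac1N\log\P\big(|X_N(z_i,r;\Lambda)-\Lambda(z_i)|\le\eps r\text{ for all }i\big)\ge-r\sigma .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling and translation, take $r=1$, $z=0$ and $\Lambda(0)=0$. Time then runs over $[-1,0]$. Choose $A\ge2K$ so that all the boxes lie in $|x|\le A$.

\emph{A periodic solution.} Let $P$ be large. At time $-1$, consider the $P$-periodic density that equals $\partial_x\Lambda$ on $[-2A,2A]$ and increases linearly from $u_+$ to $u_-$ on $[2A,P-2A]$. For large $P$, the characteristics from the linear part do not cross in unit time. Keeping the antishock, we obtain a weak solution $w$ that equals $\Lambda$ for $|x|\le A$. Its slope is Lipschitz away from the ridge and its translates. With $\Ent(g)=\int_{-P/2}^{P/2}\eta(g')\,dx$, it follows that
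\begin{equation}\label{e.ent}
\Ent(w(0,\cdot))-\Ent(w(-1,\cdot))=\sigma .
\end{equation}

Run the stationary process on the circle of $PN$ sites, with product marginal $\pi$. Lift its height to the line, normalized by $h_N(-1,0)=w(-1,0)$. By Mogulskii's theorem \cite[Theorem 5.1.2]{DeZe}, its profile at a fixed time, modulo constants, satisfies the large deviation principle in the uniform norm with good rate $\Ent$. Let $\mathsf S_\eps$ be the event that $|h_N-w|\le\eps$ on $\{-1\}\times[-P,P]$. It is independent of the clocks.

\emph{Proof of \textup{(i)}.} Let $\mathsf P_\eps=\{X_N(0,1;\Lambda)\ge-\eps\}$. Suppose $2K\le|x|\le P/2$. The cone of $(0,x)$ contains no point of the set $\Sigma$ of $w$, so $S_1[w(-1,\cdot)](x)=w(0,x)$ by \eqref{e.defect}. Also, the boxes $B((0,x),1)$ and $B(0,1)$ have disjoint interiors on the circle.

By Corollary~\ref{c.hydro}, with probability tending to one, $X_N((0,x),1;w)$ is within $\eps$ of $w(0,x)$ on a finite $\eps$-net of such $x$. This event, $\mathsf P_\eps$ and $\mathsf S_\eps$ are independent. Their intersection has probability at least
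\[
\P(\mathsf P_\eps)\,e^{-N\Ent(w(-1,\cdot))-o(N)} .
\]
On the intersection, outside a negligible event, Proposition~\ref{p.local} shows that $g=h_N(0,\cdot)$ satisfies
\[
g(0)\ge w(0,0)-C\eps,\qquad |g(x)-w(0,x)|\le C\eps\quad\text{for }2K\le|x|\le P/2 .
\]
By compactness and lower semicontinuity, the infimum of $\Ent$ over such profiles converges, as $\eps\to0$, to the infimum for $\eps=0$.

That infimum is $\Ent(w(0,\cdot))$. Indeed, by Jensen's inequality we may take $g$ linear on $[-2K,0]$ and on $[0,2K]$. Its entropy is then increasing in $g(0)$, because the left slope exceeds the right slope. Mogulskii's upper bound at time $0$ and \eqref{e.ent} now prove (i), with $\eps$ depending on the slopes.

For uniformity, note that there is nothing to prove if $\sigma\le\theta$, and that the pairs of slopes with $\sigma\ge\theta$ form a compact set. Suppose $\eps$ works for one pair with $\theta/2$. By Lemma~\ref{l.stable} and the continuity of $\sigma$, the value $\eps/2$ then works for all nearby pairs with $\theta$.

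\emph{Proof of \textup{(ii)}.} For a function $g$ of time and space, put $g^*(t,x)=-g(-1-t,-x)$. Since time reversal gives the mirror image, $h_N^*$ is again the height function of the stationary process, up to an additive constant. The weak solution $w^*$ has only convex kinks, so its set $\Sigma$ is empty. Thus $w^*(0,\cdot)=S_1[w^*(-1,\cdot)]$.

Modulo constants, $h_N^*$ starts in any given neighborhood of $w^*(-1,\cdot)$ with probability at least $e^{-N\Ent(w(0,\cdot))-o(N)}$. By Corollary~\ref{c.hydro} and Proposition~\ref{p.local}, it then ends close to $w^*(0,\cdot)$ with conditional probability tending to one. Hence, for every $\eps'>0$,
\[
\P\big(|h_N-w|\le\eps'\text{ on }\{-1,0\}\times[-P,P]\big)\ge e^{-N\Ent(w(0,\cdot))-o(N)} .
\]
Let $\eps'<\eps/3$. Outside a negligible event, the event on the left implies both $\mathsf S_{\eps'}$ and the event in (ii). These two are independent. Also,
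\[
\lim_{\eps'\to0}\limsup_{N\to\infty}\tfrac1N\log\P(\mathsf S_{\eps'})\le-\Ent(w(-1,\cdot)).
\]
Divide by $\P(\mathsf S_{\eps'})$, let $N\to\infty$ and then $\eps'\to0$, and use \eqref{e.ent}.
\end{proof}

\subsection{Proof of the large deviation principle}

\begin{proof}[Proof of Theorem~\ref{t.ldp}]
We prove \eqref{e.goal}. If $h\in\mathcal L$ is not a tame weak solution, then $I^-(h)=\infty$ by Proposition~\ref{p.finite}, and $I(h)=\infty$ by Lemma~\ref{l.tame}. So let $h$ be tame. By Proposition~\ref{p.IJ}, we must show $I^+(h)\le J(h)\le I^-(h)$. Fix $\delta>0$ and take the tents of Lemma~\ref{l.grid}. For small $r$, the \emph{central boxes} $B(z_{k,j},r)$ have disjoint interiors. There are at most $nT/r$ of them.

\emph{Upper bound.} Fix $\theta>0$, and take $\eps$ from Lemma~\ref{l.tent}(i). For small $r$, property (c) shows that all functions in some neighborhood of $h$ are within $\eps r/3$ of $\Lambda_{k,j}$ on each central box. Corollary~\ref{c.bk} and Lemma~\ref{l.tent}(i) give
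\[
I^-(h)\ge r\sum_{k,j}\sigma_{k,j}-nT\theta .
\]
Let $r\to0$, then $\theta\to0$, then $\delta\to0$. We obtain $I^-(h)\ge J(h)$.

\emph{Lower bound.} Fix $M>0$ and a small $r$, and put $\mathcal J=r\sum_{k,j}\sigma_{k,j}$. Let
\[
\mathcal W_k=\{(t_k,x):\ |x|\le M+K(T-t_k)\}.
\]
Let $\mathcal N_k$ consist of a finite $\delta r$-dense subset of $\mathcal W_k$ together with the points $z_{k,j}$. For $\eps\in(0,\delta)$, impose the following conditions at the points $z=(t_k,x)\in\mathcal N_k$, for all $k\ge1$:
\begin{align}
|X_N(z,r;\Lambda_{k,j})-\Lambda_{k,j}(z)|&\le\eps r&&\text{if $z$ is near $z_{k,j}$},\label{e.near}\\
|X_N(z,r;h)-S_r[h(t_{k-1},\cdot)](x)|&\le\delta r&&\text{if $z$ is far}.\label{e.far}
\end{align}
The conditions \eqref{e.near} for different pairs $(k,j)$ involve disjoint sets of rings, by (b). By Lemma~\ref{l.tent}(ii), they all hold with probability at least $e^{-N\mathcal J-o(N)}$, whatever the value of $\eps$.

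By Corollary~\ref{c.hydro}, each of the finitely many conditions \eqref{e.far} fails with probability at most $e^{-c'N}$, where $c'>0$ does not depend on $\eps$. The box of a far point is disjoint from the interiors of all central boxes. So, by Lemma~\ref{l.tent}(i), the probability that \eqref{e.near} holds at every $z_{k,j}$ while some condition \eqref{e.far} fails is at most
\[
e^{-N(\mathcal J-nT\theta+c')+o(N)},
\]
once $\eps$ is small in terms of $\theta$. Choose $\theta<c'/(nT)$. It follows that all the conditions \eqref{e.near} and \eqref{e.far} hold together with probability at least $e^{-N\mathcal J-o(N)}$.

On this event, let $E_k=\sup_{\mathcal W_k}|h_N-h|$. The box of a point of $\mathcal W_k$ has its base in $\mathcal W_{k-1}$. Apply Proposition~\ref{p.local} at each point of $\mathcal N_k\cap\mathcal W_k$, using (c) at near points and (d) at far points. Since slopes are bounded, we get, outside a negligible event,
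\[
E_k\le E_{k-1}+e_k+C\delta r .
\]
Here $r$ is so small that the error in (c) is at most $\delta r$. Since $E_0\to0$, summing gives $\max_kE_k\le C\delta$ for large $N$. By Lemma~\ref{l.compact}, the times between the $t_k$ add an error of at most $Cr$. Thus, for all small $r$,
\[
\liminf_{N\to\infty}\tfrac1N\log\P\Big(\sup_{[0,T]\times[-M,M]}|h_N-h|\le C\delta\Big)\ge-\mathcal J .
\]
As $r\to0$, $\mathcal J\to J_\delta\le J(h)$. Since $\delta$ and $M$ are arbitrary, $I^+(h)\le J(h)$.
\end{proof}

\section{Generalizations}\label{s.gen}

\subsection{The circle and random initial data}
Theorem~\ref{t.ldp} also holds on the circle of $N$ sites, with $I$ computed over one period. In the proof, one counts $\Sigma$ over one period and replaces each window $\mathcal W_k$ by the whole circle. Everything else takes place in small boxes and is unchanged.

The initial data may also be random. Suppose they are independent of the clocks and satisfy a large deviation principle with speed $N$ and good rate $I_0$. Then $h_N$ satisfies the large deviation principle with rate $I_0(h(0,\cdot))+I(h)$. Indeed, the events about the variables $X_N$ used above are independent of the initial data, and the negligible bounds are uniform in them. So both local estimates are multiplied by the probability that $h_N(0,\cdot)$ is near $h(0,\cdot)$. For the stationary process with law $\nu_\rho$, $0<\rho<\kappa$, and $\h(0,0)=0$, the rate of a profile with $h(0,0)=0$ is
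\[
\int\big(\eta(u_0)-\eta(\rho)-\eta'(\rho)(u_0-\rho)\big)\,dx+I(h),\qquad u_0=\partial_xh(0,\cdot).
\]

\subsection{Models not covered}
We have used bounded slopes throughout, for compactness and for finite speed of propagation. So the theorem does not include the KPZ equation or the log-gamma polymer, whose profiles of finite cost need not be Lipschitz. We expect the analogous statement for the KPZ equation, with quadratic $f$ and $\eta$, but do not prove it here. Fluxes with an inflection point would need a replacement for the Hopf--Lax formula in Lemma~\ref{l.defect}.

\appendix

\section{Proof of the fixed time formula}\label{s.app}

\begin{proof}[Proof of Corollary~\ref{c.step}]
By the contraction principle, we must minimize $I(h)$ over weak solutions that start from $h_0$ and end at $g$. By \eqref{e.super} and $f\ge0$, such a solution satisfies $S_th_0\le h(t,\cdot)\le h_0$. In particular $\bar g=S_Th_0\le g\le h_0$. The two bounds agree for $|x|\ge Vt$. Put
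\[
E(t)=\int\big(\eta(\partial_xh(t,x))-\eta(\partial_xS_th_0(x))\big)\,dx .
\]
Then $|E(t)|\le Ct$, and $E$ is lower semicontinuous because $\eta$ is convex. The rarefaction $S_th_0$ produces no entropy. So $E'$ is the projection of $\mu_h$ onto the time axis, and $E(T)\le I(h)$.

Conversely, for a profile $g$ with $\bar g\le g\le h_0$, let
\[
w(t,x)=\inf_v\big[g(x+v(T-t))+(T-t)L(v)\big].
\]
The bound $g\ge S_Th_0$ gives $w(0,\cdot)\ge h_0$. The function $h_0$ is the minimum of two planes that do not depend on time, so $g\le h_0$ gives $w(0,\cdot)\le h_0$. Finally, $-w(T-t,-x)$ is a Hopf--Lax solution. Hence $w$ is a weak solution from $h_0$ to $g$, its slope is continuous in time in $L^1_{\rm loc}$, and $\mu_w\ge0$. It follows that $I(w)=E(T)$.
\end{proof}

\end{document}
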